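\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{example}[equation]{Example}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Ga}{\mathbb G_{\mathrm a}}
\newcommand{\Line}{\mathbb P^1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathfrak d}
\newcommand{\qq}{\mathfrak q}
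\newcommand{\iter}[1]{^{\langle #1\rangle}}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title[Decompositions of iterates]{On decompositions of iterates of rational functions in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zieve and M\"uller proved that if a complex polynomial $f$ of degree $n>1$ is not conjugate to $X^n$ or $\pm T_n$, then every decomposition of an iterate of $f$ comes from the $k$th iterate for some $k\le\log_2(n+2)$. We prove such a theorem for all separable rational functions which are not dynamically affine, in every characteristic and with no restriction on wild ramification. Our bound is $k\le\max(C,\log_\ell n)$, where $\ell$ is the least prime factor of $n$ and $C$ is an absolute constant. In particular $k\le\log_2 n$ for all large $n$, and this is best possible in every characteristic.
\end{abstract}

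\maketitle

\section{Introduction}

In 1922 Ritt \cite{Ritt} described the ways of writing a complex polynomial as a composition of polynomials of lower degree. Questions in dynamics call for such a description for all iterates $f\iter{e}$ of a polynomial at once, and this was provided by Zieve and M\"uller \cite[Thm.~1.4]{ZM}. Suppose that $f\in\C[X]$ has degree $n>1$, and is conjugate neither to $X^n$ nor to $\pm T_n$, where $T_n$ is the Chebychev polynomial. They showed that if $a\circ b=f\iter{e}$ then
\begin{equation}\label{form}
a=f\iter{i}\circ\hat a,\qquad b=\hat b\circ f\iter{j},\qquad \hat a\circ\hat b=f\iter{k}
\end{equation}
for some $\hat a,\hat b$ and some $i,j,k\ge0$ with $k\le\log_2(n+2)$. This was a main step in the description of polynomials whose orbits have infinite intersection \cite{GTZ}.

The proof rests on Ritt's theorems, which fail for rational functions, and also for polynomials whose degree is divisible by the characteristic \cite[\S5]{ZM}. Nevertheless, Zieve conjectured (see \cite{CM}) that $k$ can be bounded in terms of $n$ for complex rational functions other than power maps, Chebychev maps and Latt\`es maps. Pakovich \cite{Ptame} proved this when the curve $f(X)=f(Y)$ has no component of genus at most one besides the diagonal. For arbitrary complex $f$ he obtained a bound depending on $n$ and $\deg(a)$ (see \cite[\S1]{Ptame}), and he showed that the iterates of a general $f$ have only the obvious decompositions \cite{Psimple,Pgeneral}. He has recently extended the theorem on orbits to complex rational functions by a different route \cite{Porbits}.

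In this paper we treat all rational functions in all characteristics, and we obtain the optimal logarithmic bound with no additive error. The exceptions are the following familiar ones \cite[\S6.8]{Silverman}.

\begin{defi}
Let $\kappa$ be an algebraically closed field, and let $\G$ be $\Gm$, $\Ga$ or an elliptic curve over $\kappa$. A nonconstant map $\psi\colon\G\to\G$ is \emph{affine} if it is an endomorphism followed by a translation. We call $f\in\kappa(X)$ \emph{dynamically affine} if there are such $\G$ and $\psi$, a finite group $\Gamma$ of group automorphisms of $\G$, and an identification of $\G/\Gamma$ with an open subset of $\Line$, such that $\psi$ induces $f$.
\end{defi}

These are the power, Chebychev and Latt\`es maps, together with the additive and subadditive polynomials in positive characteristic \cite{Bridy}.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $\kappa$ be an algebraically closed field, and let $f\in\kappa(X)$ be a separable rational function of degree $n>1$ which is not dynamically affine. Let $\ell$ be the least prime factor of $n$. If $a,b\in\kappa(X)$ satisfy $a\circ b=f\iter{e}$, then \eqref{form} holds for some $\hat a,\hat b\in\kappa(X)$ and some $i,j,k\ge0$ with
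\[
k\le\max(C,\log_\ell n).
\]
\end{thm}

Thus $k\le\log_2n$ whenever $n\ge2^C$, and $k\le C$ whenever $n$ is prime. The term $\log_\ell n$ is attained for $n=\ell^k$ with $k\ge2$ in every characteristic other than $\ell$, and $\lfloor\log_2n\rfloor$ is attained for infinitely many $n$ in characteristic $2$. Separability cannot be dropped. Nor can the constant $C$, since the bound $\log_2(n+2)$ fails for a quadratic rational function over $\C$. Our $C$ is effectively computable but large, and we do not determine its best value. In particular, for complex polynomials of small degree the bound of \cite{ZM} remains the better one.

The proof has three steps. We first use the genera of the components of $f\iter{i}(X)=f\iter{i}(Y)$ to define a length function on a locally compact Galois group, and we apply a packing argument to its balls. This shows that if $k$ is large then a map closely related to $f$ is equivariant under a large group of translations of $\Gm$ or $\Ga$. If moreover $\ell^k>n$, then the order of this group is nearly as large as $n$. Next we use this symmetry to control the left factors of iterates. Finally, we identify $k$ with a quantity bounded by the length of a nilpotent endomorphism of a group of translations.

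We set up the length function in the next section. The three steps occupy Sections~\ref{sec:sym}, \ref{sec:many} and~\ref{sec:count}, and the last of these also contains the examples. In the appendix we prove a characterization of dynamically affine maps which is used in the first step.

\section{Intermediate fields and genera}\label{sec:fields}

We fix the following notation.
\begin{itemize}
\item $\kappa$ is algebraically closed of characteristic $p\ge0$. If $p=0$ then every positive integer counts as prime to $p$.
\item $f\in\kappa(X)$ is separable of degree $n>1$, and $\ell$ is the least prime factor of $n$.
\item $\Omega$ is a separable closure of $K=\kappa(x)$, and $\sigma$ is a $\kappa$-automorphism of $\Omega$ with $\sigma x=f(x)$.
\item For a subfield $L\subset\Omega$, we put $L_i=\sigma^iL$ and $G_L=\Gal(\Omega/L)$.
\item $P=\bigcup_{i\in\mathbb Z}K_i$ and $G=\bigcup_{i\in\mathbb Z}G_{K_i}$.
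\item $\len$ denotes the number of prime factors, with multiplicity, of a positive integer or of the order of a finite group.
\end{itemize}

\subsection{General formalism}
Note that $K_{i+1}\subset K_i$, and that $K_i=\kappa(f\iter{i}(x))$ for $i\ge0$.

\begin{defi}
A \emph{function field} is a subfield $L\subset\Omega$ which is a finite extension of some $K_i$. Its \emph{volume} is $\vol(L)=n^i/[L:K_i]$. We call $L$ \emph{intermediate} if $L\subset P$, and \emph{stable} if $L_1\subset L$. The \emph{span} of an intermediate field $E$ is the least $k\ge0$ such that $K_{j+k}\subset E\subset K_j$ for some $j$.
\end{defi}

Intermediate fields have genus zero, and the degree of an extension of intermediate fields divides a power of $n$. If $Z=\kappa(z)$ is stable and intermediate, then $\sigma z=f_Z(z)$ for a separable $f_Z$ of degree $n$. Replacing $f$ by $f_Z$ leaves $P$ and $G$ unchanged, and divides all volumes by $\vol(Z)$.

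Suppose $a\circ b=f\iter{e}$, and let $k$ be the span of $E=\kappa(b(x))$. The corresponding $j$ satisfies $0\le j\le j+k\le e$. We can write $b=\hat b\circ f\iter{j}$ and $f\iter{j+k}=\hat a\circ b$, and then \eqref{form} follows by cancelling on the right. Conversely, the span is at most $k$ whenever \eqref{form} holds. So our task is to bound spans.

\begin{lemma}\label{length}
If $Z\subset Z'$ are stable intermediate fields and $\lambda=\len[Z':Z]$, then $Z'_\lambda\subset Z$.
\end{lemma}

\begin{proof}
The fields $ZZ'_i$ decrease to $Z$. Since $ZZ'_{i+1}=Z\sigma(ZZ'_i)$, they decrease strictly until they reach $Z$.
\end{proof}

\subsection{A length function}
For a function field $L$ of genus $g_L$, put $\chi(L)=(2g_L-2)\vol(L)$. If $L\subset L'$ has different $\mathfrak D_{L'/L}$, then Riemann--Hurwitz says
\[
\chi(L')-\chi(L)=\vol(L')\deg\mathfrak D_{L'/L}\ge0.
\]
We extend $\chi$ to directed unions of function fields by taking suprema; thus $\chi(P)=0$. Both $\vol$ and $\chi$ are preserved by $G$, and are multiplied by $n$ under $\sigma$. For $g\in G$ put
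\[
\epsilon(g)=\chi(P\cdot gP)\ge0.
\]

\begin{lemma}\label{genus}
Let $L,L',T$ be function fields or directed unions of such.
\begin{enumerate}
\item If $T\subset L\cap L'$ then $\chi(LL')+\chi(T)\le\chi(L)+\chi(L')$. In particular, $\chi(LL'P)\le\chi(LP)+\chi(L'P)$.
\item We have $\epsilon(g^{-1})=\epsilon(g)$, $\epsilon(gg')\le\epsilon(g)+\epsilon(g')$ and $\epsilon(\sigma g\sigma^{-1})=n\epsilon(g)$.
\item If $g\in G_L$ then $\epsilon(g)\le2\chi(LP)-\chi(L)$. For intermediate $L$ this says $\epsilon(g)\le2\vol(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we may assume all fields are function fields. After completing at a place, the ring of integers of $L$ is generated over that of $T$ by one element, whose minimal polynomial over $L'$ divides its minimal polynomial over $T$. Hence $\mathfrak D_{LL'/L'}$ is at most the pullback of $\mathfrak D_{L/T}$, which gives (1). The inequality in (2) is (1) for $P\cdot gP$ and $gP\cdot gg'P$ over $gP$, and the rest of (2) is clear. For (3), apply (1) to $LP$ and $g(LP)$ over $L$.
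\end{proof}

The following result is proved in the appendix.

\begin{thm}\label{affine}
These are equivalent:
\begin{enumerate}
\item $f$ is dynamically affine;
\item $\epsilon$ vanishes identically;
\item for some stable intermediate $Z$, we have $\epsilon\le n^{-50}\vol(Z)$ on $G_Z$.
\end{enumerate}
\end{thm}

\subsection{Lifts}
We will sometimes enlarge $P$.

\begin{lemma}\label{lift}
Let $Z$ be a stable intermediate field, and let $Y$ be a function field of genus zero with $Y=ZY_1$. Then $Y$ and $P$ are linearly disjoint over $Z$. For intermediate $E$, put $E'=EY_i$ with $i$ large. Then $\sigma$ acts on a generator of $K'$ by a separable rational function $\tilde f$ of degree $n$, we have $\bigcup K'_i=YP$, and the span of $E'$ for $\tilde f$ equals the span of $E$ for $f$. If $\tilde f$ is dynamically affine then so is $f$.
\end{lemma}

\begin{proof}
For $j\le i$ we have $Z_jY_i=Y_j$, and $[Y_j:Z_j]=[Y_i:Z_i]$. Hence $Y_i$ and $P$ are linearly disjoint over $Z_i$, the field $EY_i$ is independent of $i$ once $Z_i\subset E$, and $E'\cap P=E$. So $E\mapsto E'$ commutes with $\sigma$, and preserves and reflects inclusions. Also $K'$ lies in some $Y_j$, so it has genus zero. The last assertion follows from Theorem~\ref{affine}(2), since $P\subset YP$.
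\end{proof}

We call $(\tilde f,E')$ a \emph{lift} of $(f,E)$.

\begin{remark}
The use of genera of components of $f(X)=f(Y)$ in this problem is due to Pakovich \cite{Ptame}, and the maps $f_Z$ are the recompositions of $f$ studied in \cite{Prec}. The groups $G_Z$ are analogues of the tidy subgroups of Willis \cite{Willis}.
\end{remark}

\section{From long decompositions to symmetries}\label{sec:sym}

From now until the end of the proof of Theorem~\ref{main}, we assume that $f$ is not dynamically affine.

\subsection{Volume estimates}
The group $G$ is locally compact, with the $G_{K_i}$ as compact open subgroups. It has a left Haar measure $\abs{\cdot}$ for which $\abs{G_L}=\vol(L)$. The automorphism $\alpha(g)=\sigma g\sigma^{-1}$ multiplies measures by $n$.

\begin{prop}\label{packing}
For $\delta>0$, the group generated by $\{g:\epsilon(g)<\delta\}$ is $G_{Z(\delta)}$ for a stable intermediate field $Z(\delta)$. On this group $\epsilon<n^7\delta$, and $\vol(Z(\delta))\le n^{57}\delta$.
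\end{prop}

\begin{proof}
Fix $j$, and let $U=\{g\in G_{K_j}:\epsilon(g)<\delta\}$. By Lemma~\ref{genus}, the set $U$ is open and symmetric, contains some $G_{K_i}$, and satisfies $U^n\subset\alpha U$. Hence it generates a group $T=G_Z$ with $Z$ stable and intermediate.

Put $r=n^7-n^6$. We claim $T=U^r$. If not, there is a geodesic $1=g_0,g_1,\dots,g_r$ in the word metric of $U$. The sets $g_{3i}U$ with $3i<r$ are disjoint subsets of $U^r$, so $\abs{U^r}\ge r\abs U/3$. On the other hand, $\alpha^3U$ generates $\alpha^3T$, in which $T$ has index $n^3\ge8$. So $(\alpha^3U)^7$, which lies in $\alpha^6U$, meets at least eight left cosets of $T$. Since $(\alpha^6U)U^r\subset(\alpha^6U)^n\subset\alpha^7U$, we obtain
\[
n^7\abs U\ge8\abs{U^r}\ge\tfrac83r\abs U\ge\tfrac43n^7\abs U,
\]
a contradiction.

Thus $\epsilon<n^7\delta$ on $T$, so $\vol(Z)\le n^{57}\delta$ by Theorem~\ref{affine}. The groups $T$ increase with $j$ and have bounded measure, so they are eventually constant.
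\end{proof}

Note that $\sigma Z(\delta)=Z(n\delta)$, and that $Z(\delta)$ decreases as $\delta$ increases. By Lemma~\ref{genus}(3), it lies in every intermediate field of volume less than $\delta/2$.

\begin{cor}\label{two}
If a function field $W$ satisfies $\chi(WP)\le\vol(W)$, then $W$ is an extension of $Z(5\vol(W))$ of degree at most $n^{60}$. If $W'$ is another such field, then $\vol(WW')\ge n^{-60}\min(\vol(W),\vol(W'))$.
\end{cor}

\begin{proof}
Lemma~\ref{genus}(3) gives $\epsilon\le4\vol(W)$ on $G_W$, which proves the first assertion. If $\vol(W)\le\vol(W')$ then both fields contain $Z(5\vol(W'))$, so $[WW':W]\le n^{60}$.
\end{proof}

Let $i_0$ be the least positive integer with $2^{i_0}\ge(60i_0+2)\log_\ell n$, and put
\begin{equation}\label{h}
h=60(i_0+2)=O(\log(2\log_\ell n)).
\end{equation}

\begin{lemma}\label{many}
Suppose $v>0$ and $0\le\eta\le n^{-2h}v$. Let $B$ be the compositum of a nonempty family of function fields $W$ with $\vol(W)\ge v$ and $\chi(WP)\le\eta$. Then $B$ is a function field with $\vol(B)\ge n^{-h}v$ and $\chi(BP)\le n^h\eta$.
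\end{lemma}

\begin{proof}
We may assume the family contains the field $K_t$ with $v\le n^t<nv$. A compositum $T$ of at most $n^h$ members has $\chi(TP)\le n^h\eta\le n^{-h}v$, so Corollary~\ref{two} applies to $T$ as long as $\vol(T)\ge n^{-h}v$. By induction on $i\le i_0$, any compositum of at most $2^i$ members therefore has volume at least $n^{-60i}v$.

Start with $K_t$, and repeatedly adjoin a member which multiplies the degree by at least $\ell$. After $2^{i_0}$ members the volume would be less than $nv\ell^{1-2^{i_0}}\le n^{-60i_0}v$. So we stop at a compositum $T$ of fewer than $2^{i_0}$ members, with $[WT:T]<\ell$ for every member $W$.

Now continue adjoining members, one at a time, while this enlarges the field. We claim that each resulting field $T'$ has $[T':T]\le n^{60}$, which will finish the proof. By induction $[T':T]\le n^{61}$. So $\vol(T')\ge n^{-h}v$, and we have used at most $2^{i_0}+61\log_2n\le n^h$ members. Put $Z=Z(5\vol(T))$ and $Z'=Z(5\vol(T'))$. Then
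\[
[T':T]\,[T:Z]=[T':Z']\,[Z':Z].
\]
The prime factors of $[Z':Z]$ divide $n$. Those of $[T':T]$ are less than $\ell$, since $T'/T$ is a compositum of extensions of degree less than $\ell$. Hence $[T':T]$ divides $[T':Z']$, which is at most $n^{60}$.
\end{proof}

\subsection{Translations}
Let $\G$ be $\Gm$ or $\Ga$, viewed inside $\Line$. When treating both groups together we write the group law additively. A \emph{symmetry} of a nonconstant $F\in\kappa(X)$ is an element $a\in\G(\kappa)$ such that
\[
F(X+a)=F(X)+\varphi(a)\quad\text{for some }\varphi(a)\in\G(\kappa).
\]
The symmetries form a group $A$, and $\varphi\colon A\to\G(\kappa)$ is a homomorphism.

\begin{lemma}\label{degree}
If $F$ is not affine then $\abs A\le\deg(F)$.
\end{lemma}

\begin{proof}
If $F$ maps a point of $\G$ outside $\G$, then the $A$-orbit of this point lies in one fiber of $F$. Otherwise $F$ is a non-affine morphism $\G\to\G$, so $\G=\Ga$ and $F$ is a polynomial. Then $F(X+t)-F(X)-F(t)+F(0)$ is nonzero, has degree less than $\deg(F)$ in $t$, and vanishes for $t\in A$.
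\end{proof}

We use Dickson's classification (see \cite{VM}). A finite subgroup $\Gamma\subset\PGL_2(\kappa)$ of order greater than $60$ is one of the following:
\begin{itemize}
\item a cyclic group of order prime to $p$;
\item a dihedral group whose rotation subgroup has order prime to $p$;
\item a conjugate of a group of maps $X\mapsto\zeta X+b$ which includes a nontrivial map $X\mapsto X+b$;
\item $\PSL_2$ or $\PGL_2$ of a finite field.
\end{itemize}
If $\Gamma$ is nonabelian then it has an abelian normal subgroup $\Gamma^\circ$ containing all others: the rotations, the maps $X\mapsto X+b$, or the trivial group. By inspection, a surjection between two such nonabelian groups induces an isomorphism between the quotients $\Gamma/\Gamma^\circ$. Recall also that a cyclic subgroup of order prime to $p$ is conjugate to a group of translations of $\Gm$, and that a finite $p$-subgroup is conjugate to a group of translations of $\Ga$.

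\begin{prop}\label{symmetry}
Let $E$ be an intermediate field of span $k\ge16h$. After passing to lifts finitely many times, there are $\G\in\{\Gm,\Ga\}$ and a stable intermediate field $M=\kappa(y)$, with $\sigma y=F(y)$, such that:
\begin{enumerate}
\item $F$ is not affine, $\ker\varphi\ne0$, and $\abs{\varphi(A)}\ge\ell^{k-15h}$;
\item $F$ has no affine left factor of degree greater than $1$, and if $\G=\Gm$ then $F$ is not of the form $X^sH(X)^e$ with $H\in\kappa(X)$ and $e>1$ prime to $p$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B(w)$ be the compositum of all intermediate fields of volume at least $w$. By Lemma~\ref{many}, this is an intermediate field of volume at least $n^{-h}w$, and it is stable since $\sigma B(w)=B(nw)$. Put $v=\vol(E)$, choose $t$ with $v\le n^t<nv$, and put
\[
\delta=n^{-6h}v,\qquad B=B(v),\qquad Z=B(n^{-h}v)\cap Z(\delta).
\]
Then $Z$ is stable, $\vol(Z)\ge n^{-2h}v$, and both $E$ and $K_t$ lie between $Z_{7h}$ and $B$.

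Put $\lambda=\len[ZK_{t+2}:Z]$ and $\lambda'=\len[ZB_2:ZK_{t+2}]$. Lemma~\ref{length} gives $K_{t+2+\lambda}\subset Z$ and $E_{2+\lambda'}\subset ZK_{t+2}$. Applying $\sigma^{7h}$, we obtain $K_{t+2+\lambda+7h}\subset E$ and $E_{2+\lambda'+7h}\subset K_t$. So $k\le\lambda+\lambda'+14h+4$, and
\begin{equation}\label{big}
[ZB_2:Z]\ge\ell^{k-15h}>60.
\end{equation}

Next let $\tilde B$ be the compositum of the fields $gL$, where $g\in G_{Z(\delta)}$ and $L$ is intermediate of volume at least $v$. We have $\chi(gL\cdot P)\le\epsilon(g)\le n^{-5h}v$. So Lemma~\ref{many} gives $\vol(\tilde B)\ge n^{-h}v$ and $\chi(\tilde BP)\le n^{-4h}v$. The group $G_{Z(\delta)}$ acts on $\tilde B$ with fixed field $\tilde B\cap Z(\delta)$. This fixed field is intermediate of volume at least $n^{-h}v$, so it lies in $Z$. Hence
\[
N=Z\tilde B,\qquad N'=ZN_1,\qquad N''=NN_1
\]
are Galois over $Z$, say with groups $\Gamma,\Gamma',\Gamma''$. Moreover $\chi(N''P)\le(n+1)n^{-2h}\vol(Z)$. If $\chi(N'')\ge0$, then Lemma~\ref{genus}(3) and Theorem~\ref{affine} would make $f$ dynamically affine. So $N''$ has genus zero.

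The group $\Gamma''$ surjects onto $\Gamma$ and $\Gamma'$, and $\Gamma'$ embeds in $\Gamma$. By \eqref{big} we have $\abs{\Gamma'}>60$. If $\Gamma'$ is abelian, put $Y=Z$. Otherwise all three groups are nonabelian, so their largest abelian normal subgroups have the same fixed field $Y$. In this case $ZY_1/Z$ is Galois and $N'/ZY_1$ is abelian, so $Y\subset ZY_1$, and comparing degrees gives $Y=ZY_1$.

In either case pass to the lift defined by $Y$, and put $M=YB_1\subset N'$. This field is stable and intermediate, and for a suitable $\G$ and generator $y$ the group $A_0=\Gal(M/Y)$ acts on $y$ by translations. It acts on $M_1$ through a subgroup of $\Gal(M_1/Y_1)$. Hence $A_0$ consists of symmetries of $F$, and $\varphi(A_0)\subset A_0$. By linear disjointness,
\[
\abs{\varphi(A_0)}=[YB_2:Y]=[ZB_2:Z].
\]
Since $M_i\subset Y$ for large $i$, the map $\varphi$ is nilpotent on $A_0$. Finally $F$ is not affine, by Theorem~\ref{affine}. This proves (1).

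Suppose (2) fails. One possibility is that $F=\psi\circ F^\flat$ with $\psi$ a separable endomorphism of $\G$ of degree greater than $1$; then put $y'=F^\flat(\sigma^{-1}y)$. Otherwise $F=X^sH^e$ with $e\ne p$ a prime not dividing $s$. Then put $\psi=X^e$ and $y'=y^{1/e}$, and pass to the lift defined by $\kappa(y')=M(\sigma y')$. In both cases $\sigma y'=F^\sharp(y')$, where $\psi\circ F^\sharp=F\circ\psi$.

Every element of $\psi^{-1}(A)$ is a symmetry of $F^\sharp$, and $\psi\varphi^\sharp=\varphi\psi$ on this group. So the image of $\varphi^\sharp$ is at least as large as that of $\varphi$. Also $\varphi^\sharp$ maps $\psi^{-1}(\ker\varphi)$ into the smaller group $\ker\psi$, so it is not injective. Thus $F^\sharp$ satisfies (1) and has more symmetries than $F$. By Lemma~\ref{degree}, after finitely many such steps (2) holds.
\end{proof}

\section{Rational functions with many symmetries}\label{sec:many}

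Let $M=\kappa(y)$, $F$, $A$ and $\varphi$ be as in Proposition~\ref{symmetry}, and put $m=\abs{\varphi(A)}$. Throughout this section we assume
\begin{equation}\label{large}
m\ge n^{1-\gamma}\quad\text{and}\quad n\ge1/\gamma,
\end{equation}
where $\gamma>0$ is a sufficiently small absolute constant. We write $U\lesssim V$ if $U\le c(n/m)^cV$ for an absolute constant $c$. This notation is used finitely many times, so we may assume that it always implies $U\le n^{0.01}V$.

Write $F=u\circ q$, where $q$ is a separable endomorphism of $\G$ with kernel $\ker\varphi$. Put $\nu=\deg(u)$, $z=q(\sigma^{-1}y)$ and $S=\kappa(z)$. Thus
\[
M\subset S\subset M_{-1}\quad\text{and}\quad y=u(z).
\]
The group $A_u=q(A)$ has order $m$ and consists of symmetries of $u$, so $m\le\nu\le n$. No nonzero translation fixes $u$. We let $A$ act on $M_{-1}$ by translating $\sigma^{-1}y$; this action preserves $S$ and $M$.

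\begin{lemma}\label{invariant}
Let $M\subsetneq L\subset M_{-1}$.
\begin{enumerate}
\item Suppose a finite group $\Gamma\subset\Aut(L/\kappa)$ is isomorphic to a subgroup of $\G(\kappa)$, and acts on $y$ by translations. Then $[L:M]\ge\abs\Gamma$. In particular, if $L$ is $A$-invariant then $[L:M]\ge m$.
\item If $L$ is $A$-invariant and $L\subset S$, then $L=S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a generator $w$ of $L$ on which $\Gamma$ acts by translations. The function expressing $y$ in terms of $w$ is a left factor of $F$, so it is not affine, and (1) follows from Lemma~\ref{degree}. In (2), the function expressing $w$ in terms of $z$ has $m$ symmetries and degree at most $\nu/m<m$. So it is affine, and it has degree one because no nonzero translation fixes $u$.
\end{proof}

\subsection{Ramification}
For roots $z',z''\in\Omega$ of $u(X)=y$, put
\[
\rho(z',z'')=\frac{\chi(\kappa(z',z''))-\chi(S)}{\vol(S)}
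=\frac{\deg\mathfrak D_{\kappa(z',z'')/\kappa(z')}}{[\kappa(z',z''):\kappa(z')]}.
\]
By Lemma~\ref{genus}(1), this is a pseudometric. Let $R=1+\min_{z'\ne z}\rho(z,z')$. We now show that $R$ is large except for one wildly ramified family.

\begin{prop}\label{small}
If $R\le n^{0.6}$ then $\G=\Gm$. Moreover, after possibly replacing $y$ and $z$ by their inverses, one of $u$ and $1/u$ equals $X^sH(X^m)$, where $H$ is a nonconstant polynomial with $H(0)\ne0$, and $s$ is a nonzero integer prime to $p$ with $\abs s\lesssim R$. The function $u$ has no critical points in $\Gm$.
\end{prop}

\begin{proof}
Let $\cC$ be the normalization of the union of the non-diagonal components of $u(X)=u(Y)$. Let $\dd=\sum_{z'}\rho(z,z')$ be the degree of the different of $\cC$ over the $X$-line. The group $A_u$ acts diagonally on $\cC$.

\emph{Step 1: we have $\dd\lesssim nR$.}
The function $Y-X$ is nonconstant on each component of $\cC$. So an $A_u$-orbit of components meets a general curve $Y=X+t$ in at least $m$ points. Each component has the same degree over the two lines, so the orbit has degree at least $m/2$ over the $X$-line.

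Join two roots of $u(X)=y$ by an edge if their distance is at most $R$. Each root has at least $m/2$ neighbors. The connected components of this graph are blocks for $G_M$, and they correspond to an $A$-invariant field $L$ with $M\subset L\subsetneq S$. By Lemma~\ref{invariant} we have $L=M$, so the graph is connected. Its diameter is at most $6\nu/m$, and the claim follows.

\emph{Step 2: if $\xi\in\Line\setminus\G$, then $Y-X$ takes $\lesssim R$ values at the points of $\cC$ over $(\xi,\xi)$.}
There are at most $2\nu/m$ orbits of components. Applying Riemann--Hurwitz to the quotient of each component by its stabilizer, we get
\[
\sum_{Q\in\cC}(\abs{\operatorname{Stab}(Q)}-1)\le\dd+4\nu.
\]
Each non-free orbit of points contributes at least $m/2$, so there are $\lesssim R$ such orbits. At most $\nu/m$ free orbits lie over $(\xi,\xi)$. Since $Y-X$ is constant on orbits, the claim follows.

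\emph{Step 3: local estimates.}
For $\xi\in\Line$, let $\cE_\xi$ be the completion of $S$ at $\xi$, viewed as an extension of the completion of $M$. Let $e_\xi$ be its degree and $d_\xi$ its different exponent. For $\xi\in\G$, the orbit of $\xi$ has size $m$, so $e_\xi,d_\xi\lesssim1$. If $u(\xi)=u(\xi')$, let $\dd(\xi,\xi')$ be the sum of the different exponents over $\cE_\xi$ of the factors of $\cE_\xi\otimes\cE_{\xi'}$. These numbers have sum $\dd$. If $\dd(\xi,\xi')=0$ then $\cE_\xi$ contains a Galois closure of $\cE_{\xi'}$. Also
\[
\dd(\xi,\xi')\ge e_{\xi'}-e_\xi\quad\text{and}\quad\dd(\xi,\xi')\ge e_\xi d_{\xi'}-e_{\xi'}d_\xi.
\]
The first inequality holds because there are at most $e_\xi$ factors, and the second by transitivity of the different. Summing the second over $\xi$ gives
\begin{equation}\label{diff}
d_{\xi'}\le\dd/\nu+2e_{\xi'}.
\end{equation}

Suppose some $t\in\G$ is a critical value. Then so are its $m$ translates by $\varphi(A)$. The different over each has degree at most $2\nu/m$, so each has at least $\nu/2$ unramified preimages. This gives $\dd\ge m\nu/2$, contrary to Step~1. Hence all critical values lie outside $\G$.

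Call a fiber over a point of $\Line\setminus\G$ \emph{mixed} if it meets $\G$. Such a fiber contains a free orbit. So by the first inequality above and \eqref{diff}, its points $\xi'\notin\G$ have $e_{\xi'},d_{\xi'}\lesssim R$. For $\xi,\xi'\in\G$ in this fiber, we have $\dd(\xi,\xi'+a)\ne0$ for at most $\dd/m<m/2$ elements $a\in A_u$. Taking $\xi'=\xi$, we see that $\cE_\xi$ is Galois, and that the subgroup of $a$ with $\cE_{\xi+a}\cong\cE_\xi$ is all of $A_u$. Letting $\xi'$ vary, we conclude that all points of $\G$ in the fiber define the same Galois extension $\cE$. Every translation of $y$ by an element of $\varphi(A)$ extends to $\cE$. If $\cE$ has degree $e$ and different exponent $d$, then $e,d\lesssim1$, and the fiber contributes
\begin{equation}\label{fiber}
\nu d/e+O(n^{0.7})
\end{equation}
to the degree $2\nu-2$ of the different of $u$.

\emph{Step 4: we have $\G\ne\Ga$.}
Suppose $\G=\Ga$, so that $p>0$. Each nonzero $a\in A_u$ is a value of $Y-X$ on $\cC$. If $u$ is a polynomial, this value can only be taken over $(\infty,\infty)$, since $u(X+a)-u(X)$ is a nonzero constant. This contradicts Step~2.

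So the fiber over $\infty$ is mixed, and \eqref{fiber} gives $d=2e$. Thus the differential $dy$ has order zero on $\cE$. The Galois group of $\cE$ fixes $dy$, so it acts trivially on the cotangent space and is a $p$-group. The extensions to $\cE$ of the translations by $\varphi(A)$ therefore form a finite $p$-group $\Pi$. Choose a tower of $\Pi$-invariant fields from $\kappa((1/y))$ to $\cE$, with steps of degree $p$ whose Galois groups are centralized by $\Pi$.

Suppose one field of the tower is $\kappa((1/w))$, where $y$ is a separable additive polynomial in $w$. Then $dy$ has order $-2$ there, so this field is not $\cE$. The next field is given by $w'^p-w'=g(w)$, where $g$ is a polynomial with $g(0)=0$ whose degree $j\le d$ is prime to $p$. If $j=1$ then the next field has the same form. So at some step $j>1$.

At this step $\Pi$ acts on $w$ through at least $m$ translations $w\mapsto w+b$. For each of them, $g(w+b)-g(w)=\sum_{i<j}c_i(b)w^i$ has the form $\beta^p-\beta$ with $\beta\in\kappa((1/w))$. Writing $j-1=j'p^r$ with $p\nmid j'$, we deduce that
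\[
\sum_{i=0}^r c_{j'p^i}(b)^{p^{r-i}}=0.
\]
The left side is a polynomial in $b$ of degree at most $j^2$. It has a nonzero linear term, since $c_{j-1}(b)$ is a nonzero constant times $b$. So $m\le d^2\lesssim1$, a contradiction.

\emph{Step 5: the shape of $u$.}
Now $\G=\Gm$. Suppose the extension $\cE$ of some mixed fiber is wild. Write its maximal tame subextension as $\kappa((1/w))$, with $w$ a root of $y$ or $1/y$. The Artin--Schreier classes of this field which split in $\cE$ form a nontrivial group of order at most $e$, and this group is invariant under at least $m$ maps $w\mapsto\zeta w$. A nonzero class is represented by a polynomial of degree $j\le d$ prime to $p$, whose leading coefficient is determined by the class. So $m/d\le e$, which is impossible.

Thus $d=e-1$, and \eqref{fiber} shows that the fibers over $0$ and $\infty$ are not both mixed. One of them is mixed, since $u$ is not affine. Hence $u$ or $1/u$ equals $X^sH(X^m)^e$, where $H$ is a nonconstant squarefree polynomial with $H(0)\ne0$. By Proposition~\ref{symmetry}(2) we have $e=1$, so $u$ has no critical points in $\Gm$.

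Put $s'=s+m\deg(H)$. Both $s$ and $s'$ are prime to $m$, and $e_0=\abs s$ and $e_\infty=\abs{s'}$. For $\xi\in\{0,\infty\}$, substituting $Y=\lambda X$ and comparing leading terms at $\xi$ shows that every nontrivial $e_\xi$th root of unity is a value of $Y/X$ over $(\xi,\xi)$. By Step~2, the prime-to-$p$ parts of $s$ and $s'$ are $\lesssim R$; in particular $p>0$. Since $p\nmid m$, the $p$-part of one of them is at most $\deg(H)\lesssim1$. After possibly inverting $y$ and $z$, we obtain $\abs s\lesssim R$. If $p\mid s$ then $d_0\ge m$, contrary to \eqref{diff}.
\end{proof}

\begin{remark}
The bound in Step~4 on translations which lift to an Artin--Schreier cover is well known; see \cite{LM} for sharper forms. The family in Proposition~\ref{small} does occur, for instance $u=X^p-X$ with $m=p-1$.
\end{remark}

\subsection{Left factors of iterates}

\begin{prop}\label{left}
After possibly inverting $y$ and $z$ when $\G=\Gm$, one of the following holds.
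\begin{enumerate}
\item[(I)] Every intermediate field $L\supsetneq M$ contains $S$, and $\Aut(S/M)=1$.
\item[(II)] We have $\G=\Gm$, and $\infty$ is the only critical point of $u$. Every intermediate field $L\supset M$ contains or is contained in $S$. Every intermediate field $L\supsetneq S$ is ramified over the point $z=0$ of $S$, and over no point of $\Gm$.
\end{enumerate}
\end{prop}

\begin{proof}
Call an intermediate field $L\supsetneq M$ \emph{bad} if it does not contain $S$. If bad fields exist, choose one lying in $M_{-i}$ with $i$ minimal. Then $ML_1\subset M_{1-i}$ is not bad, so $LM_{-1}$ either equals $M_{-1}$ or contains $S_{-1}$. Hence this $L$ satisfies
\begin{equation}\label{bad}
L\subset M_{-1}\quad\text{or}\quad[LS:S]\ge\nu.
\end{equation}

\emph{Case 1: $R>n^{0.6}$.}
Here $\Aut(S/M)=1$, since otherwise $R=1$. If $L$ is bad then some $g\in G_L$ moves $z$, and Lemma~\ref{genus}(3) gives
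\[
R-1\le\rho(z,gz)\le2+\epsilon(g)/\vol(S)\le2+2\nu/[L:M].
\]
So $[L:M]\le3n^{0.4}$. The compositum of two bad fields thus has degree less than $\nu$ over $M$, and is again bad. A bad field satisfying \eqref{bad} must lie in $M_{-1}$, and then the compositum of its $A$-conjugates contradicts Lemma~\ref{invariant}(1). So (I) holds.

From now on $u$ is as in Proposition~\ref{small}, and we take $q=X^r$, where $r>1$ is prime to $p$. Since $F$ has no critical points in $\Gm$ and maps $\{0,\infty\}$ into itself, $P/S$ is unramified over $\Gm$. Let $\Delta$ be the set of places of $\Omega$ over the point $u(0)$ of $M$, and let $W\subset\Delta$ consist of those at which $z$ vanishes. If $s>0$ then $P/M$ is unramified at each place in $\Delta\setminus W$. At each place in $\Delta$, exactly $\abs s$ roots of $u(X)=y$ vanish.

\emph{Case 2: $s=1$.}
Suppose an intermediate field $L\supsetneq S$ is unramified over $z=0$. The cyclic extension $L(z^{1/r})/L$ is ramified at each of the $[L:S]$ zeros of $z$. It has genus zero, so it has just two branch points. Hence $[L:S]=2$, and $r$ divides the order of each pole of $z$ on $L$. But $L/S$ is ramified only over $\infty$, so $p=2$ and $r\mid2$, which is impossible.

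Now let $L\supset M$ be intermediate with $L\not\subset S$. By what we just proved for $LS$, the extension $L/M$ is ramified at some $\qq\in W$. It is then ramified at $g\qq$ for every $g\in G_L$, so $g\qq\in W$. Thus $g^{-1}z$ vanishes at $\qq$, whence $g^{-1}z=z$. So $L\supset S$, and (II) holds.

\emph{Case 3: $s\ne1$.}
We first show that no bad field $L$ lies in $M_{-1}$. Such a field gives a decomposition $X^{rs}H(X^{rm})=a\circ b$ with $\deg(a)>1$. It suffices to show that $b$ is a monomial up to a M\"obius map on the left, since then $L$ is the fixed field of a subgroup of $\ker\varphi$, and so contains $S$.

Suppose $s>1$, and take $a,b$ to be polynomials. Consider the largest field between $M$ and $M_{-1}$ which is unramified over $M$ at the place $\sigma^{-1}y=0$. It is $A$-invariant, fixed pointwise by $\ker\varphi$, and different from $S$. So it equals $M$, by Lemma~\ref{invariant}(2). Hence $b(0)$ is a critical point of $a$. Since $0$ is the only finite critical point of $a\circ b$, the polynomial $b-b(0)$ is a monomial.

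Suppose $s<0$. If $a$ has two poles then $b$ is totally ramified at $0$ and $\infty$, as required. If $a$ has one pole then $\deg(a)$ divides $rs$, and so is prime to $p$. The compositum of the $A$-conjugates of $L$ has at most two places over $u(0)$, each of index $\deg(a)$ by Abhyankar's lemma. Its degree over $M$ is then at most $2r\abs s<m$, contrary to Lemma~\ref{invariant}(1).

In particular, no field lies strictly between $M$ and $S$. Also $S/M$ is not Galois, since the fiber containing $0$ has unequal multiplicities. So $\Aut(S/M)=1$. By \eqref{bad}, it remains to exclude a bad field $L$ with $c:=[LS:S]\ge\nu$. We will show that $G_L$ preserves $W$.

Let $\mu$ be the $G_M$-invariant probability measure on $\Delta$. For an intermediate field $T\supset M$ and $\qq\in\Delta$, let $\theta_T(\qq)$ be the different exponent of $T/M$ at $\qq$ divided by the ramification index. This increases with $T$; let $\theta_P$ be the limit. Since intermediate fields have genus zero, Riemann--Hurwitz gives
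\begin{equation}\label{integral}
\int_\Delta(\theta_P-\theta_T)\,d\mu\le2/[T:M].
\end{equation}
The function $u$ has $d_\infty/e_\infty=2-(s+1)/s'$, where $s'=s+m\deg(H)$. So $d_\xi/e_\xi\le9/4$ for all $\xi$, and if $s<0$ then $\theta_P\ge2$ on $\Delta\setminus W$. Consider the $G_L$-invariant set
\[
W'=\{\qq\in\Delta:0<\theta_L(\qq)\le7/4\}.
\]

On $W$ we have $\theta_P=1+(\theta'-1)/(r\abs s)$, where $\theta'$ is the analogous function for $P/M_{-1}$. Apply the analogue of \eqref{integral} to $S_{-1}/M_{-1}$ over the point $0$. It shows that $\theta'\le5/2$, and hence $\theta_P\le7/4$, outside a proportion $8/\nu$ of $W$. At a place of $W$ where $\theta_L=0$, we have $\theta_P-\theta_{LS}\ge1/(2\abs s)$. Since $\mu(W)=\abs s/\nu$, inequality \eqref{integral} bounds the proportion of such places by $4/c$. Therefore
\[
\mu(W\setminus W')\le12\mu(W)/\nu.
\]

Conversely, $W'\setminus W$ is empty if $s>0$, and by \eqref{integral} it has measure at most $8/[L:M]$ if $s<0$. Fix $\qq_0\in W$. The set of $g\in G_M$ with $g^{-1}\qq_0\in W'$ is a union of cosets $gG_L$, and contains at least half of $G_S$. The group $G_S$ meets $c$ cosets, in sets of equal measure. So $\mu(W')\ge c/(2[L:M])$. It follows that $(c/2-8)/[L:M]\le\mu(W)$, and hence
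\[
\mu(W'\setminus W)\le32\mu(W)/\nu.
\]

Thus $\mu(W\setminus gW)\le44\mu(W)/\nu$ for $g\in G_L$. But $\mu(W\cap gW)/\mu(W)$ is the proportion of the conjugates of $gz$ over $S$ which vanish at $\qq_0$. So either $W\subset gW$, or this proportion is at most $\abs s/(\abs s+1)$. The latter is impossible, as $\abs s\lesssim n^{0.6}$. Hence $G_L$ preserves $W$, as does $G_S$. These groups generate $G_M$, because $L\cap S=M$. Since $G_M$ is transitive on $\Delta$ and $W\ne\Delta$, this is a contradiction. So (I) holds.
\end{proof}

\section{Bounding the span}\label{sec:count}

Keep the notation and hypotheses of Section~\ref{sec:many}, and fix one of the alternatives (I), (II) which holds. The \emph{position} of an intermediate field $E$ is the largest $j$ such that $E\subset M_j$ in case (I), or such that $E\subset S_j$ in case (II). By a translation of $M_i$ or $S_i$ we mean a translation of its generator $\sigma^iy$ or $\sigma^iz$.

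\begin{lemma}\label{translate}
If $E$ has position $j$, then $G_E$ acts on $M_i$ by translations for every $i\ge j$.
\end{lemma}

\begin{proof}
This is clear for large $i$. Assume it holds for some $i>j$, and pick $g\in G_E$. By Proposition~\ref{left}, the $g$-invariant field $EM_i$ contains $S_i$, strictly so in case (II). Then $gS_i$ is an intermediate field of degree $\nu$ over $M_i$, so $gS_i=S_i$ by the same proposition.

In case (I), the commutator of $g|_{S_i}$ with a translation by an element of $A_u$ fixes $M_i$, and so is trivial. A M\"obius map which centralizes $A_u$ is a translation. In case (II), the map $g|_{S_i}$ fixes the unique critical point $\infty$ of $u$. It also permutes the branch points of $EM_i/S_i$, so it fixes $0$. In both cases $g$ translates $\sigma^iz=q(\sigma^{i-1}y)$, and hence translates $\sigma^{i-1}y$.
\end{proof}

Let $\cA$ be the group of $a\in A$ for which $\varphi(a),\varphi^2(a),\dots$ are all defined and are eventually zero. Then $\varphi$ is a nilpotent endomorphism of $\cA$. So every prime factor of $\abs\cA$ divides $\abs{\ker\varphi}$, which divides $n$. By Lemma~\ref{degree},
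\begin{equation}\label{order}
\ell^{\len\cA}\le\abs\cA\le n.
\end{equation}
If $E$ has position $j$, then $G_E$ acts on $M_j$ through a subgroup $\Gamma_E\subset\cA$, with fixed field $E\cap M_j$. It acts on $M_{j+i}$ through $\varphi^i(\Gamma_E)$. We will repeatedly use the fact that a finite abelian group has length greater than $i$ if it has a nilpotent endomorphism whose $i$th power is nonzero.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose an intermediate field $E$ has span $k>C$, and that $\ell^k>n$. Then $h=O(\log k)$ by \eqref{h}. For $C$ large enough, Proposition~\ref{symmetry} therefore applies and gives
\[
n\ge m\ge\ell^{(1-\gamma)k}\ge\max(n^{1-\gamma},1/\gamma).
\]
So \eqref{large} holds. After applying powers of $\sigma$ to $E$ and $M$, we may assume that $K$ has position $0$ and that
\[
K_k\subset E\subset K,\qquad K_{k-1}\not\subset E,\qquad E\not\subset K_1.
\]
The position $j$ of $E$ satisfies $0\le j\le k$. Since $G_K\subset G_{K_1}$, we have $\varphi(\Gamma_K)\subset\Gamma_K$. By \eqref{order} we have $\len\cA<k$.

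In case (I), the field $K_i$ is the fixed field of $\Gamma_K$ in $M_i$. If $j<k$, then $K_{k-1}\not\subset E$ says that $\varphi^{k-1-j}(\Gamma_E)\not\subset\Gamma_K$. Hence $\len(\cA/\Gamma_K)\ge k-j$. If $j>0$, then $E\not\subset K_1$ implies $\varphi^{j-1}(\Gamma_K)\ne0$. Hence $\len\Gamma_K\ge j$. So $\len\cA\ge k$, a contradiction.

In case (II), the group $\cA$ is cyclic, so $\varphi$ preserves all its subgroups. Put $\Gamma^*=\Gamma_K+\ker\varphi$. The field $K_{k-1}$ lies in $S_{k-1}\cap K_{k-2}$, which is the fixed field of $\Gamma^*$ in $M_{k-2}$. So if $j\le k-2$ then $\varphi^{k-2-j}(\Gamma_E)\not\subset\Gamma^*$, and
\begin{equation}\label{up}
\len\bigl((\Gamma_E+\Gamma^*)/\Gamma^*\bigr)\ge k-1-j.
\end{equation}
If $j\ge2$, then $G_{K_1}$ acts on $M_{j-1}$ through $\varphi^{j-2}(\Gamma_K)$, and acts nontrivially on $S_j\supset E$. So $\varphi^{j-1}(\Gamma_K)\ne0$. Thus $\len\Gamma^*\ge\max(1,j)$ for every $j$.

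Since $\len\cA<k$, these inequalities force $0<j<k$, $\len\Gamma^*=j$ and $\len\cA=k-1$. If $j=1$ then $\Gamma^*=\ker\varphi$. If $j\ge2$ then $\Gamma^*=\Gamma_K$ and $\varphi^{j-1}(\Gamma^*)\ne0$. Either way $\ker\varphi$ has prime order. So $\cA$ is cyclic of prime power order, and its subgroups form a chain.

If $j\le k-2$ then \eqref{up} gives $\Gamma_E=\cA$. In this case $E\not\subset M_j$, since otherwise $E=M_j^{\cA}\subset K_j\subset K_1$; put $D=E$. If $j=k-1$ then $\Gamma_K=\cA$. In this case $K_j\not\subset M_j$, since otherwise $K_{k-1}=M_j^{\cA}\subset E$; put $D=K_j$.

In both cases $M_j\subsetneq DM_j\subset S_j$, and $\Gal(DM_j/D)\cong\cA$ acts on $M_j$ by translations. Lemma~\ref{invariant}(1) gives $\nu\ge\abs\cA\ge\ell^{k-1}$. Hence $n=\nu\abs{\ker\varphi}\ge\ell^k$, which is again a contradiction.
\end{proof}

We now show that the theorem is sharp. For a separable dynamically affine map, the iterates have bounded ramification indices on $\G/\Gamma$, and the complement of $\G/\Gamma$ is finite and totally invariant. So a separable map is not dynamically affine if it has a fixed critical point with more than one preimage. This applies to the point $\infty$ in the first two examples, which are modelled on \cite[Example~4.9]{ZM}.

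\begin{example}
Let $\ell\ne p$ be prime, let $k\ge2$, and put $n=\ell^k$ and $f=X^{n-\ell}+X^{-\ell}$. If $\zeta^n=1$ then $f(\zeta X)=\zeta^{-\ell}f(X)$. So $E=\kappa(x^n)$ contains $K_i$ just when $i\ge k$. Also $E\not\subset K_1$, as these distinct fields have equal volume. Thus $E$ has span $k=\log_\ell n$.
\end{example}

\begin{example}
Let $p=2$ and $k\ge2$. Put $\wp=X^2+X$, $b=\wp\iter{k}$ and $f=\wp+1/b$, so that $n=2^k+2$. If $b(a)=0$ then $f(X+a)=f(X)+\wp(a)$. So $E=\kappa(b(x))$ contains $K_i$ just when $i\ge k$, and $E\not\subset K_1$ by degrees. Thus $E$ has span $k=\lfloor\log_2n\rfloor$.
\end{example}

\begin{example}
Over $\C$, let $f=(X^2-1)/(X^2+1)$. This is conjugate to a map whose second iterate was decomposed by Zieve (see \cite{CM}). Its critical point $0$ is periodic and has infinite backward orbit, so $f$ is not dynamically affine. The involution $X\mapsto\sqrt{-1}/X$ negates $f\iter2=-2X^2/(X^4+1)$, and hence fixes $f\iter3$. Its fixed field is not $K_1=\C(x^2)$, so it has span $3>\log_2(n+2)$.
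\end{example}

\begin{example}
Suppose $p>0$ and $f=g\circ X^{p^r}$, with $r>0$ and $g$ separable of degree greater than $1$. Then $f\iter e=a\circ X^{p^{re}}$ with $a$ separable, and \eqref{form} forces $k=e$. The same happens for the dynamically affine map $f=X^6$, with $a=X^{2^e}$ and $b=X^{3^e}$.
\end{example}

\appendix
\section*{Appendix: Dynamically affine maps}

Here we prove Theorem~\ref{affine}. Over $\C$ one could appeal to the classification of maps with a Euclidean orbifold. In the presence of wild ramification we keep track of differents instead.

\begin{proof}[Proof of Theorem~\ref{affine}]
Suppose $f\circ\pi=\pi\circ\psi$, where $\psi$ is affine and $\pi\colon\G\to\G/\Gamma$ is the quotient map. For each $\tau\in\Gamma$ there is $\tau'\in\Gamma$ with $\psi\tau=\tau'\psi$. Since $\psi$ is finite, the map $\tau\mapsto\tau'$ is injective, hence bijective. It follows that every $\pi\circ\psi\iter i$ is Galois. So the Galois closure of every $f\iter i$ has genus at most one, and (2) holds. Clearly (2) implies (3), for every $Z$.

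It remains to show that (3) for $Z=K$ implies (1). Indeed, for general $Z$ this shows that $f_Z$ is dynamically affine, which gives (2), and hence (3) for $K$.

Let $L$ be the Galois closure of $K_{-20}/K$, and let $N$ be that of $K_{-20}/K_2$. For $i=0,1,2$ the field $L_i$ is Galois over $K$ and lies in $N$. The field $N$ is generated by at most $n^{22}$ conjugates $gK_{-20}$, each with $\epsilon(g)\le n^{-48}$. So Lemma~\ref{genus} gives
\begin{equation}\label{A1}\tag{A1}
-2n^{i-20}\le\chi(L_i)\le\chi(N)\le n^{-26}.
\end{equation}
For a Galois extension $T/K$ and $t\in\Line$, let $e_t(T)$ be the ramification index over $t$, and let $\theta_t(T)$ be the different exponent divided by $e_t(T)$. Then $\theta_t(T)\ge1-1/e_t(T)$ and $\chi(T)=-2+\sum_t\theta_t(T)$.

\emph{Case 1: $e_t(L)\le n^4$ for all $t$.}
By \eqref{A1}, the extension $L/K$ has at most four branch points. So $\chi(L)$ has denominator at most $n^{16}$, and \eqref{A1} forces $\chi(L)=0$. Let $W$ be the fixed field of the translations in $\Gal(L/K)$. It is the smallest field of genus one between $K$ and $L$, and $[W:K]\le24$.

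The Galois extension $WW_1/K$ has degree at most $576$ and lies in $N$, so it has genus one by \eqref{A1}. Its smallest subextension of genus one lies in both $W$ and $KW_1$, and hence equals $W$. Comparing degrees gives $W=KW_1$. Thus $f$ lifts to a self-map of the curve of $W$, and such a map is affine.

The group $\Gal(W/K)$ contains no nontrivial translations. So either it is cyclic, or the curve is supersingular with $p\in\{2,3\}$ and the group has a normal subgroup of order $p$ with a unique fixed point. In both cases the group fixes a point. Taking this point as the origin shows that $f$ is dynamically affine.

\emph{Case 2: $e_t(L)>n^4$ for some $t$.}
If $f\iter i(\xi)=t$ with $0\le i\le2$, then $e_\xi(L_i)>n^2$, so $\theta_\xi(N)\ge3/4$. By \eqref{A1}, at most two points $\xi$ arise in this way, even as $t$ varies. It follows that they form a totally invariant set. If there are two of them then $f$ is conjugate to $X^{\pm n}$. So we may assume $f$ is a polynomial, and that $e_\xi(L)\le n^4$ and $e_\xi(L_1)\le e_{f(\xi)}(L)\le n^4$ for all finite $\xi$.

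If $N/L_i$ were ramified over a finite point, with $i\in\{0,1\}$, then $\chi(N)-\chi(L_i)\ge1/(2n^4)$, contrary to \eqref{A1}. So $L$, $L_1$ and $N$ have the same completions over each finite $\xi$; write $\theta_\xi$ for the common value. Transitivity of the different in $L/K_{-1}/K$ gives
\[
e_f(\xi)\,\theta_{f(\xi)}=\theta_\xi+\ord_\xi(f'),
\]
where $e_f(\xi)$ is the ramification index of $f$. Summing over finite $\xi$, we get
\begin{equation}\label{A2}\tag{A2}
\sum_{\xi\ne\infty}\theta_\xi=\frac{\deg(f')}{n-1}\le1.
\end{equation}

A wild point has $\theta_\xi\ge1$, with equality only if its ramification groups satisfy $\abs{I_1}=2$ and $I_2=1$. In that case $\abs{I_0}=2$, since $I_0/I_1$ acts faithfully on $I_1/I_2$ \cite[Ch.~IV, Prop.~9]{Serre}. Hence, after translating $x$, the completions of $L$ over finite points are those of a cyclic extension $W=K(y)$ of one of the forms
\[
y^2=x(x-c),\qquad y^2+y=c/x,\qquad y^r=x.
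\]
Here $c\ne0$; in the first form $p\ne2$, in the second $p=2$, and in the third $r\ge1$ is prime to $p$.

The extension $KW_1/K$ is cyclic of degree dividing $[W:K]$, and is tame at infinity. Over finite points it has the same completions as $L_1$, and hence as $W$. Since the affine line has no nontrivial unramified cover which is tame at infinity, these properties imply $KW_1=W$. In the first two forms, the part of the curve of $W$ over the affine line is $\Gm$, and the Galois group acts by inversion in a suitable coordinate. Then $f$ lifts to a self-map of $\Gm$, and we are done.

In the third form we have $r\mid n-1$ by \eqref{A2}, and $\sigma y=F(y)$ for a polynomial $F$. At finite places both $W$ and $W_1$ have the same completions as $L_1$, so $F'$ is a nonzero constant. We must show that $F$ is an affine map of $\Ga$.

Put $N^*=NW$ and $e^*=e_\infty(N^*)$, and note that $e^*\ge e_\infty(N)\ge n^{20}$. The extension $N^*/N$ is tame, and is unramified at finite places. So $\chi(N^*)\le\chi(N)+n^{-20}\le2n^{-20}$. The differential $dy$ has order zero at all finite places of $N^*$, and has the same order at all infinite places. That order is therefore $e^*\chi(N^*)$.

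Let $y'\ne y$ be a root of $F(Y)=F(y)$, and put $T=\kappa(y,y')$. Since $W=KW_1$ and $N/K_1$ is Galois, we have $T\subset N^*$. Also $[T:K]\le n^2$. So at an infinite place of $T$, the ramification index $e$ of $N^*/T$ is at least $e^*/n^2$, and the order of $dy$ at this place of $T$ is at most
\[
\frac{e^*\chi(N^*)-(e-1)}{e}\le3n^{-18}-1<0.
\]
An exact differential has no simple poles, so this order is at most $-2$. But the divisor of $dy$ on $T$ is supported at the infinite places, and has degree at least $-2$. Hence $T$ has just one infinite place.

Since $F'$ is constant, $y'-y$ is a unit at every finite place, and so is constant. Thus $F$ is invariant under a group of $n$ translations, and $F-F(0)$ is additive. So $f$ is the quotient of an affine map of $\Ga$ by the $r$th roots of unity.
\end{proof}

\end{document}
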